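\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cors}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{The uniform spectral gap problem for relatively Anosov representations}
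\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Selberg's $3/16$ theorem to the thin subgroups of arithmetic groups, of any real rank, that are Anosov or relatively Anosov. Examples are integral Hitchin groups and the monodromy group of the mirror quintic. This makes the affine sieve available in Euclidean balls for these groups. More generally, we show that every unitary representation with a spectral gap has ball averages that decay like a power of the radius, at a rate depending only on the gap.
\end{abstract}

\section{Introduction}

Let $\mathbf G\subset\SL_N$ be a connected semisimple $\mathbb Q$-group, let $\G$ be a finitely generated Zariski-dense subgroup of $\mathbf G(\Z)$, and let $\G(q)$ be the kernel of reduction modulo $q$ on $\G$. The series
$$\sum_{\g\in\G(q)}\|\g\|^{-z}$$
all have the same abscissa of convergence $\delta$. The \emph{Uniform Spectral Gap Problem} asks for an $\eps>0$, independent of $q$, such that they extend to $\re z>\delta-\eps$ with $\delta$ as their only pole. In quantitative form, it asks that the matrices of norm at most $T$ be equidistributed modulo $q$, for $q$ up to a power of $T$. This is the input needed to sieve the elements of $\G$ by size.

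For $\G=\SL(2,\Z)$ one has $\delta=2$, and Selberg's bound $\lambda_1\geq3/16$ \cite{Sel} gives the half-plane $\re z>3/2$. Other lattices are treated by harmonic analysis on $\G(q)\backslash\mathbf G(\R)$, see Gorodnik--Nevo \cite{GN} and Nevo--Sarnak \cite{NS}.

Our concern is with \emph{thin} groups, those of infinite index in $\mathbf G(\Z)$. For these, the problem has been solved in real hyperbolic geometry. Subgroups of $\SL(2,\Z)$ were treated by Gamburd \cite{Gam}, Bourgain--Gamburd--Sarnak \cite{BGS2} and Oh--Winter \cite{OW}. Subgroups of $\mathrm{SO}(n,1)$ were treated by Mohammadi--Oh \cite{MO} and by Sarkar \cite{Sar1,Sar2}, who has recently reached the geometrically finite case.

In higher rank, the Cayley graphs of $\G/\G(q)$ are known to be expanders \cite{SGV,SG}, and this gives a sieve ordered by word length \cite{BGS1,SGS}. For a \emph{fixed} Anosov group there are exponential mixing and prime orbit theorems \cite{CS,DMS}, and continuations of Poincar\'e series \cite{GLW}. See \cite{KOP} for local mixing in the presence of cusps. We know of no solution of the problem for a thin Zariski-dense subgroup of a simple group of higher rank. This work solves it for the following class.

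Let $\G$ be a finitely generated group, hyperbolic relative to a finite and possibly empty family of peripheral subgroups. We assume that its Bowditch boundary $\partial\G$ has more than two points. For a matrix $g$, put $\|g\|^2=\tr(gg^t)$.

\begin{defi}[see \cite{KL,ZZ}]\label{def}
A representation $\rho:\G\to\SL(d,\R)$ is \emph{relatively Anosov} if there are continuous equivariant maps $\mathsf L$ and $\mathsf H$, from $\partial\G$ to the lines and to the hyperplanes of $\R^d$, such that:
\begin{itemize}
\item[-] $\mathsf L(x)\not\subset\mathsf H(y)$ when $x\neq y$;
\item[-] if $\g_n\to x$ and $\g_n^{-1}\to y$, then every limit of $\rho(\g_n)/\|\rho(\g_n)\|$ has image $\mathsf L(x)$ and kernel $\mathsf H(y)$.
\end{itemize}
\end{defi}

Without peripheral subgroups, these are the projective Anosov representations \cite{Lab,GW}. Every Zariski-dense Anosov or relatively Anosov subgroup of a semisimple group gives a strongly irreducible example, through a suitable linear representation of the ambient group. This includes geometrically finite groups in rank one. Thin examples in higher rank are the Hitchin subgroups of $\SL(3,\Z)$ in \cite{LRT}, and the seven thin Calabi--Yau hypergeometric subgroups of $\mathrm{Sp}(4,\Z)$ (Filip \cite{Fil}, who calls the property log-Anosov).

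From now on $\delta$ is the abscissa of convergence of $\sum_\g\|\rho(\g)\|^{-z}$. Let $\lambda(\g)$ be the logarithm of the spectral radius of $\rho(\g)$. If $\G$ is torsion-free, put
$$\zeta_\G(z)=\prod_{[\g]}(1-e^{-z\lambda(\g)})^{-1},$$
the product being over the primitive loxodromic conjugacy classes.

\begin{thmA}[See Section \ref{s:main}]
Let $\G\subset\mathbf G(\Z)$ be Zariski-dense in $\mathbf G$, and let $\rho:\G\to\SL(d,\R)$ be strongly irreducible and relatively Anosov. There are $\eps,c,C>0$ such that the following holds whenever $q$ is square-free or a prime power.
\begin{enumerate}
\item[i)] For all $g\in\G$ and $T\geq1$,
$$\Big|\#\{\g\in g\G(q):\|\rho(\g)\|\leq T\}-\frac{cT^\delta}{[\G:\G(q)]}\Big|\leq CT^{\delta-\eps}.$$
In particular $\sum_{\g\in\G(q)}\|\rho(\g)\|^{-z}$ extends to $\re z>\delta-\eps$, with a simple pole at $\delta$ and no other.
\item[ii)] If $\G$ is torsion-free, then $\zeta_{\G(q)}/\zeta_\G$ extends to $\re z>\delta-\eps$ with no zero and no pole.
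\end{enumerate}
If $\mathbf G=\SL_N$, this holds for all $q\geq1$.
\end{thmA}

The error term carries no power of $q$. One deduces the sieve bounds that \cite{NS} gives for lattices.

\begin{cors}
Assume moreover that $\mathbf G$ is simply connected, and that $\rho$ extends to an algebraic representation of $\mathbf G(\R)$ with compact kernel. Let $f_1,\dots,f_k$ be integer polynomials whose zero sets in $\mathbf G$ are distinct geometrically irreducible hypersurfaces, and let $f=f_1\cdots f_k$. There is $r$ such that, for large $T$,
\begin{align*}
\#\{\g:\|\rho(\g)\|\leq T,\ \text{all $|f_i(\g)|$ are prime}\}&\ll T^\delta/(\log T)^k,\\
\#\{\g:\|\rho(\g)\|\leq T,\ \text{$f(\g)$ has at most $r$ prime factors}\}&\gg T^\delta/(\log T)^k.
\end{align*}
\end{cors}

Arithmetic enters Theorem A only through expansion. Fix a finite generating set $\Sigma$ of $\G$. A unitary representation $\pi$ of $\G$, of any dimension, \emph{has gap} $\kappa>0$ if $\max_{g\in\Sigma}|\pi(g)\mathsf v-\mathsf v|\geq\kappa|\mathsf v|$ for every vector $\mathsf v$.

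\begin{thmB}[See Section \ref{s:main}]
Let $\rho:\G\to\SL(d,\R)$ be strongly irreducible and relatively Anosov. For every $\kappa>0$ there are $\eps,C>0$ such that every unitary representation $\pi$ with gap $\kappa$ satisfies
$$\Big\|\sum_{\|\rho(\g)\|\leq T}\pi(\g)\Big\|\leq CT^{\delta-\eps}\qquad(T\geq1).$$
The number of terms in the sum is $cT^\delta+O(T^{\delta-\eps})$, with $c>0$.
\end{thmB}

For lattices, bounds of this kind are in \cite{GN}. Our $\eps$ is not explicit, and we make no claim about thin groups that are not relatively Anosov.

The starting point is the idea of Sambarino \cite{Sam}. He reads the size of $\rho(\g)$ as a H\"older cocycle over $\partial\G$, and uses it as the time of a flow with a Markov coding. The remaining information becomes a group extension of this flow, to which Ruelle operators apply. In \cite{Sam} the extension is by a vector space. Here it is by the unitary group of $\pi$, and the estimates have to be uniform in $\pi$.

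Two ingredients make this possible. The first is a coding of the elements of $\G$ by a free semigroup on countably many letters, which generates $\G$ and absorbs the cusps. The second is a form of Dolgopyat's method \cite{Dol} that needs neither conformality nor a doubling measure. For Schottky surfaces, a high frequency estimate uniform in $\pi$ is due to Magee--Naud \cite{MN}.

Section \ref{s:cocycle} introduces the cocycle and Section \ref{s:coding} builds the coding. Section \ref{s:ruelle} estimates the twisted Ruelle operators. The results above are deduced in Section \ref{s:main}.

\section{The norm cocycle}\label{s:cocycle}

Fix a strongly irreducible relatively Anosov representation $\rho$. The kernel $K$ of $\G\to\PGL(d,\R)$ is finite. The sum in Theorem B is $\#K$ times the corresponding sum for $\G/K$, composed with the projection on the $K$-fixed vectors. We therefore assume $K=1$, and regard elements of $\G$ as matrices of determinant one, up to sign. Put $\ell(g)=\log\|g\|$ and $\alpha(g)=\log(\sigma_1(g)/\sigma_2(g))$, where $\sigma_1\geq\sigma_2\geq\cdots$ are the singular values.

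\subsubsection*{Contraction}

Consider the positive semidefinite symmetric matrices of trace one, with the scalar product $\langle x,y\rangle=\tr(xy)$ and its norm $|\cdot|$. A line of $\R^d$ is identified with the orthogonal projection onto it. Put
$$g\cdot x=\frac{gxg^t}{\tr(gxg^t)},\qquad\beta(g,x)=\tfrac12\log\tr(gxg^t),\qquad o=\tfrac1d\mathrm{Id},\qquad g^*=g^t\cdot o.$$
We abbreviate $g\cdot x$ to $gx$. Then $\beta(gh,x)=\beta(g,hx)+\beta(h,x)$, and
\begin{equation}\label{e:beta}
\beta(g,x)=\ell(g)+\tfrac12\log\langle g^*,x\rangle\leq\ell(g),\qquad\ell(gh)=\beta(g,ho)+\ell(h).
\end{equation}

By Definition \ref{def}, $\alpha(g)\to\infty$ as $g\to\infty$ in $\G$. If $g_n\to x$ and $g_n^{-1}\to y$, then $g_no\to\mathsf L(x)$ and $g_n^*\to\mathsf H(y)^\perp$. The identity $g_ng_n^{-1}=1$ gives $\mathsf L(y)\subset\mathsf H(y)$, so $\mathsf L$ is injective. The set $\Lambda=\mathsf L(\partial\G)$ is thus perfect and minimal, and $X=\G o\cup\Lambda$ is compact.

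\begin{lemma}\label{l:contr}
For $\eta>0$ there is $C_\eta$ such that, if $g\in\G$ and $x,y\in X$ are at distance at least $\eta$ from $g^{-1}o$, then
$$\langle g^*,x\rangle\geq C_\eta^{-1},\qquad|gx-gy|\leq C_\eta e^{-\alpha(g)}|x-y|,\qquad|gx-go|\leq C_\eta e^{-\alpha(g)}.$$
In particular $\|gh\|\geq C_\eta^{-1}\|g\|\|h\|$ if $|ho-g^{-1}o|\geq\eta$.
\end{lemma}

\begin{proof}
Suppose that $\langle g_n^*,x_n\rangle\to0$ with $|x_n-g_n^{-1}o|\geq\eta$. Each $g^*$ is definite, so $g_n\to\infty$. We may assume that $g_n^{-1}\to y\in\partial\G$ and $x_n\to x\neq\mathsf L(y)$. Then $\langle\mathsf H(y)^\perp,x\rangle=0$. This is absurd, because $x$ is either definite or a line transverse to $\mathsf H(y)$.

On matrices of trace one, $|x\wedge y|\leq|x-y|\leq\sqrt d\,|x\wedge y|$. The two largest singular values of $x\mapsto gxg^t$ are $\sigma_1^2$ and $\sigma_1\sigma_2$. Hence
$$|gx-gy|\leq\frac{\sqrt d\,e^{-\alpha(g)}|x-y|}{\langle g^*,x\rangle\langle g^*,y\rangle}.$$
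Since $\langle g^*,o\rangle=1/d$, this gives the next two bounds. The last assertion follows from (\ref{e:beta}).
\end{proof}

\begin{lemma}\label{l:points}
There are $\xi^+,\xi^-\in\Lambda$, in different orbits and with trivial stabilizers, and a sequence $(g_n)$ in $\G$ with $g_n^{\pm1}o\to\xi^\pm$.
\end{lemma}

\begin{proof}
A proper subspace meets $\Lambda$ in a nowhere dense set. Otherwise, by minimality, finitely many proper subspaces would cover $\Lambda$, against strong irreducibility. So the fixed set of each $g\neq1$ is nowhere dense in $\Lambda$, and Baire's theorem provides $\xi^\pm$. The limits of $(go,g^{-1}o)$ as $g\to\infty$ form a nonempty closed $\G\times\G$-invariant subset of $\Lambda^2$. By minimality it is all of $\Lambda^2$.
\end{proof}

\subsubsection*{Cusps}

The \emph{exponent} of $E\subset\G$ is the infimum of the $z>0$ for which $\sum_{g\in E}\|g\|^{-z}$ converges. The exponent $\delta$ of $\G$ is finite because $\G$ is discrete, and positive because $\G$ has exponential growth.

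\begin{thm}[Canary--Zhang--Zimmer \cite{CZZ}]\label{t:czz}
Every peripheral subgroup of $\G$ has exponent smaller than $\delta$.
\end{thm}

\begin{lemma}\label{l:pieces}
There is $\eta>0$ with the following property. For every $L$ there is $Q_L\subset\G$, of exponent smaller than $\delta$, such that each $\g\in\G$ is a product $b_1\cdots b_k$ of elements of $Q_L$ satisfying, for $i<k$,
$$\|b_i\|\geq L,\qquad|(b_1\cdots b_{i-1})^{-1}o-b_io|\geq\eta,\qquad|b_i^{-1}o-b_{i+1}\cdots b_ko|\geq\eta.$$
\end{lemma}

\begin{proof}
The group $\G$ acts properly on a proper geodesic hyperbolic space with boundary $\partial\G$, cocompactly outside an invariant family of separated horoballs \cite{Bow}. Fix a point $m$ of this space, and $R$ such that the complement of the horoballs lies in the open $R$-neighborhood of $\G m$.

Let $L'$ be large, and follow a geodesic from $m$ to $\g m$. Put $t_0=0$. Let $t_i$ be the first time, at least $t_{i-1}+L'$, at which the geodesic is within $R$ of a point $\g_im$. When there is no such time before the endpoint, stop with $\g_k=\g$. Put $\g_0=1$ and $b_i=\g_{i-1}^{-1}\g_i$.

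Between $t_{i-1}+L'$ and $t_i$ the geodesic stays in one horoball. So $b_i\in F\cup FPF$, for a peripheral subgroup $P$ and a finite set $F$ depending on $L'$. Let $Q_L$ be the union of these finitely many sets. Its exponent is smaller than $\delta$ by Theorem \ref{t:czz}.

For $i<k$, the elements $b_i$ leave every finite set as $L'\to\infty$. The Gromov products at $m$ of the two pairs in the statement are bounded in terms of $R$. On the other hand, if $g\to\infty$ and $|go-ho|\to0$, then the Gromov product of $gm$ and $hm$ tends to infinity, because $\mathsf L$ is injective. This gives $\eta$, independently of large $L'$.
\end{proof}

\section{A Markov coding of $\G$}\label{s:coding}

Let $4\eta_0$ be the least distance between two of the points $\xi^+,\xi^-,o$. Write $B^\pm(r)$ for the open ball of radius $r$ about $\xi^\pm$ in $X$.

\subsubsection*{A free semigroup}

We build a single rectangle with the Markov property. The construction adapts that of nice sets in complex dynamics (Rivera-Letelier \cite{RL}). A different coding, for real hyperbolic manifolds with cusps, is due to Li--Pan \cite{LP}.

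\begin{prop}\label{p:markov}
For $0<R\leq\eta_0$, there are open neighborhoods $U^\pm\subset B^\pm(R)$ of $\xi^\pm$ and a monoid $\cS\subset\G$ such that:
\begin{enumerate}
\item[i)] If $s\in\cS-\{1\}$, then $s^{\pm1}U^\pm\subset U^\pm$, $s^{\pm1}o\in B^\pm(R)$, and $s^{\pm1}$ is $\frac12$-Lipschitz on $U^\pm$. A product of $n$ such elements has norm at least $2^n$.
\item[ii)] If $s\in\G$, $sU^+$ meets $U^+$ and $sU^-$ meets $U^-$, then $s\in\cS\cup\cS^{-1}$.
\item[iii)] If $\g_n\to\infty$ and $\g_n^{\pm1}o$ converge to points of $U^\pm$, then $\g_n\in\cS$ for large $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r>0$ be small. Put $B_j^\pm=B^\pm(jr)$ and $\Omega_s=\{x\in X:|x-s^{-1}o|\geq\eta_0\}$. The stabilizers of $\xi^\pm$ are trivial. So the elements $s\neq1$ such that $sB_3^+$ meets $B_3^+$, or $sB_3^-$ meets $B_3^-$, leave every finite set as $r\to0$. By Lemma \ref{l:contr}, such an $s$ is $\eps$-Lipschitz on $\Omega_s$ and sends $\Omega_s$ within $\eps$ of $so$, where $\eps\to0$ with $r$. Moreover $\beta(s,\cdot)\geq\ell(s)-C_0$ on $\Omega_s$, with $C_0\geq\ell(1)$ independent of $r$.

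\emph{An alternative.} Suppose that $s\neq1$, that $x$ and $x'=sx$ lie in $B_2^+$, and that $y$ and $y'=sy$ are at distance at least $3\eta_0$ from $\xi^+$. Exactly one of $x,y$ lies in $\Omega_s$, since $|x-y|$ and $|x'-y'|$ exceed $2\eta_0$.

If it is $x$, call $s$ \emph{forward}. Then $s^{-1}o$ is within $\eta_0$ of $y$, so $B_3^+\subset\Omega_s$. Hence $sB_3^+$ has diameter less than $r$, and $|so-x'|\leq\eps$. If it is $y$, then $|so-y'|\leq\eps$. In that case $x'\in\Omega_{s^{-1}}$, and $s^{-1}$ is forward.

\emph{Nesting.} Let $\cP$ consist of $1$ and of the $s$ with $s^{\pm1}B_3^\pm\subset B_3^\pm$ and $s^{\pm1}o\in B^\pm(\eta_0)$. For such an $s$ one has $B^\pm(\eta_0)\subset\Omega_{s^{\pm1}}$, so $s^{\pm1}$ sends $B^\pm(\eta_0)\cup\{o\}$ into $B^\pm(3r+2\eps)$. Thus $\cP$ is a monoid. We claim that, for distinct $s_0,s_1\in\cP$ with $\ell(s_0)\leq\ell(s_1)$,
\begin{equation}\label{e:nest}
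s_1B_2^+\cap s_0B_1^+\neq\emptyset\ \Longrightarrow\ s_1B_2^+\subset s_0B_2^+.
\end{equation}
Apply the alternative to $s=s_0^{-1}s_1$, with $x'\in B_1^+$, $y=s_1^{-1}o$ and $y'=s_0^{-1}o$. If $s^{-1}$ were forward, we would have
$$\ell(s_0)\geq\beta(s_0,x')=\beta(s_1,x)+\beta(s^{-1},x')\geq\ell(s_1)+\ell(s^{-1})-2C_0>\ell(s_1).$$
So $s$ is forward, and $sB_2^+\subset B_2^+$.

\emph{The rectangle.} Join $s,s'\in\cP$ by an edge when $sB_1^+$ meets $s'B_1^+$. If $F\subset\cP$ is finite and connected, and $s_0\in F$ has least norm, then $\bigcup_{s\in F}sB_1^+\subset s_0B_2^+$. This follows by induction on $\#F$, applying (\ref{e:nest}) to an element of least norm in each component of $F-\{s_0\}$.

Let $U^+$ be the union of the $sB_1^+$, over the component of $1$ in $\cP$. As $1$ has least norm, $U^+\subset B_2^+$. Left multiplication by $\cP$ preserves edges. Hence, if $s\in\cP$ and $sU^+$ meets $U^+$, then $sU^+\subset U^+$. Define $U^-$ symmetrically, from $\cP^{-1}$ and $\xi^-$, and put
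$$\cS=\{s\in\cP:sU^+\subset U^+,\ s^{-1}U^-\subset U^-\}.$$

For small $r$, items i) and iii) follow from the above and from Lemma \ref{l:contr}. For ii), apply the alternative with $x,x'\in U^+$ and $y,y'\in U^-$, and say that $s$ is forward. Then $sB_3^+\subset B_3^+$ and $so\in B^+(\eta_0)$. Therefore $B_3^-\subset\Omega_{s^{-1}}$, and $s^{-1}y'=y$ gives $s^{-1}B_3^-\subset B_3^-$ and $s^{-1}o\in B^-(\eta_0)$. So $s\in\cP$, and then $s\in\cS$.
\end{proof}

Call $g\in\G$ a \emph{cut} of $\g$ if $g^{-1}o\in U^-$ and $g^{-1}\g o\in U^+$. Let $\cE$ be the set of elements with no cut. Let $\cA$ be the set of elements of $\cS-\{1\}$ that are not a product of two elements of $\cS-\{1\}$, and put
\begin{align*}
\cU&=\{u:u^{-1}o\in U^-,\ su^{-1}o\notin U^-\text{ for all }s\in\cS-\{1\}\},\\
\cV&=\{v:vo\in U^+,\ s^{-1}vo\notin U^+\text{ for all }s\in\cS-\{1\}\}.
\end{align*}

\begin{lemma}\label{l:free}
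The monoid $\cS$ is free on $\cA$ and generates the group $\G$. Multiplication is a bijection $\cU\times\cS\times\cV\to\G-\cE$, and the cuts of $ua_1\cdots a_nv$ are the elements $ua_1\cdots a_j$ with $0\leq j\leq n$.
\end{lemma}

\begin{proof}
Write $g\leq g'$ if $g^{-1}g'\in\cS$. By Proposition \ref{p:markov} i) this is an order, and $\cA$ generates $\cS$. By ii), the cuts of $\g$ are totally ordered. They are finite in number, since $\|g\|\ll\|\g\|$ for a cut $g$.

By i), anything between two cuts is a cut. So consecutive cuts differ by a letter of $\cA$. Likewise the least cut lies in $\cU$, and the greatest cut $g$ has $g^{-1}\g\in\cV$. Conversely, the elements $ua_1\cdots a_j$ are cuts of $ua_1\cdots a_nv$. The definitions of $\cU,\cA,\cV$ exclude a cut before, between or after them. This proves the bijection. It also proves freeness, because $g_n$ is a cut of $g_n^2$ for large $n$, so that $\cU$ and $\cV$ are nonempty.

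Let $\g\in\G$. Since $\g\xi^+\neq\xi^-$, Lemma \ref{l:contr} gives $(g_n\g g_n)^{\pm1}o\to\xi^\pm$. By iii), both $g_n$ and $g_n\g g_n$ lie in $\cS$ for large $n$. So $\cS$ generates $\G$.
\end{proof}

\subsubsection*{The exponent of the alphabet}

For $0<r\leq\eta_0$, call $g$ an \emph{$(r,K)$-cut} of $\g$ if $g^{-1}o\in B^-(r)$, $g^{-1}\g o\in B^+(r)$, and both $\|g\|$ and $\|g^{-1}\g\|$ exceed $K$. Let $E(r,K)$ be the set of elements with no such cut.

\begin{lemma}\label{l:stable}
Given $r,K,\eta$, there is $K'$ such that the following holds. Let $g$ be an $(r/2,K')$-cut of $b$, and let $x,y\in X$ satisfy $|x-bo|\geq\eta$ and $|y-b^{-1}o|\geq\eta$. Then $g^{-1}x\in B^-(r)$ and $g^{-1}by\in B^+(r)$. If $x=p^{-1}o$ and $y=p'o$, then $pg$ is an $(r,K)$-cut of $pbp'$.
\end{lemma}

\begin{proof}
Write $b=gh$. As $|g^{-1}o-ho|\geq2\eta_0$, Lemma \ref{l:contr} shows that $|bo-go|$ and $|b^{-1}o-h^{-1}o|$ tend to $0$ as $K'\to\infty$. So $|x-go|$ and $|y-h^{-1}o|$ are at least $\eta/2$. By the same lemma, $|g^{-1}x-g^{-1}o|$ and $|hy-ho|$ tend to $0$, while $\|pg\|\gg\|g\|$ and $\|hp'\|\gg\|h\|$.
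\end{proof}

The next result is an analogue of Yang's growth tightness of barrier-free elements \cite{Yang}. Its first step is Kesten's argument for irreducible bridges \cite{Kes}.

\begin{prop}\label{p:gap}
Each $E(r,K)$ has exponent smaller than $\delta$. So do $\cA$, $\cU$, $\cV$ and $\cE$.
\end{prop}

\begin{proof}
We first show that $\sum_{\g\in E(r,K)}\|\g\|^{-\delta}<\infty$. Use an auxiliary monoid $\cS'$, with alphabet $\cA'$, given by Proposition \ref{p:markov} for $R=r/2$. It is free and the norm is submultiplicative. So for $z>\delta$,
$$\sum_{n\geq1}\Big(\sum_{a\in\cA'}\|a\|^{-z}\Big)^n\leq\sum_{s\in\cS'}\|s\|^{-z}<\infty.$$
Hence $\sum_{a\in\cA'}\|a\|^{-\delta}\leq1$.

By Proposition \ref{p:markov} iii), minimality and compactness, there is a finite set $F$ such that all but finitely many $\g$ satisfy $s=f\g f'\in\cS'$ for some $f,f'\in F$. The points $fo$ and $f'^{-1}o$ are at positive distance from $\Lambda$. So if $\g\in E(r,K)$ is large, Lemma \ref{l:stable} gives $s\in E(r/2,K')$.

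Write $s=a_1\cdots a_n$. By Proposition \ref{p:markov} i), at each junction of this word the prefix or the suffix has norm at most $K'$. So $s$ consists of a single letter, with a bounded prefix and a bounded suffix. Thus $E(r,K)\subset F'\cup F'\cA'F'$ with $F'$ finite, and the series converges.

Now take $\eta$ from Lemma \ref{l:pieces} and the corresponding $K'$ from Lemma \ref{l:stable}. Factor $\g\in E(r,K)$ as $b_1\cdots b_k$. Then $\|\g\|\geq C_\eta^{1-k}\prod\|b_i\|$, and for $i<k$ the element $b_i$ lies in
$$W_L=\{b\in Q_L\cap E(r/2,K'):\|b\|\geq L\}.$$
By the first step, we can fix $L$ so that $C_\eta^z\sum_{b\in W_L}\|b\|^{-z}<1$ at $z=\delta$. Since $Q_L$ has smaller exponent, this persists for some $z<\delta$ above that exponent. Summing over $k$ shows that $\sum_{\g\in E(r,K)}\|\g\|^{-z}<\infty$.

Finally, fix $u_0\in\cU$, $v_0\in\cV$, and $r$ with $B^\pm(r)\subset U^\pm$. By Lemma \ref{l:free}, the sets $\cE$, $\cU v_0$, $u_0\cV$ and $u_0\cA v_0$ lie in $E(r,\max(\|u_0\|,\|v_0\|))$.
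\end{proof}

We fix $U^\pm$, $\cS$, $u_0$, $v_0$ and this last $r$ for the rest of the paper.

\subsubsection*{Periodic words}

This subsection is needed only for zeta functions. A loxodromic $\g$ has attracting and repelling points $\g^+,\g^-\in\Lambda$, and $\lambda(\g)=\beta(\g,\g^+)$. Each $s\in\cS-\{1\}$ is loxodromic, with $s^\pm\in\overline{U^\pm}$. Let $\cS_0$ be the set of loxodromic $\g$ with $\g^\pm\in U^\pm$.

\begin{lemma}\label{l:periodic}
The set $\cS_0$ is contained in $\cS$, and is stable under powers, roots and cyclic permutations of words. Two of its elements are conjugate only if they are cyclic permutations of each other.

There is $\cR\subset\G$, of exponent smaller than $\delta$ and on which $\ell-\lambda$ is bounded, that contains $\cS-\cS_0$ and meets every loxodromic class disjoint from $\cS_0$.
\end{lemma}

\begin{proof}
The inclusion follows from Proposition \ref{p:markov} ii). Positive powers and roots have the same fixed points. If $s=as'\in\cS_0$, the fixed points of $s'a$ are $s's^+\in U^+$ and $a^{-1}s^-\in U^-$. If $s,s'\in\cS_0$ and $sg=gs'$, then $g\in\cS^{\pm1}$ by ii). So $s$ and $s'$ are conjugate in the free monoid, that is, cyclic permutations of each other.

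A complete geodesic cannot stay in a horoball. So for some $0<\eta\leq\eta_0$, every loxodromic class contains a $\g$ with $|\g^+-\g^-|\geq2\eta$. The elements of $\cS-\{1\}$ also satisfy this inequality. For such $\g$, one of $\g^\pm$ is at distance at least $\eta$ from $\g^{-1}o$, and at that point $\beta(\g,\cdot)\geq\ell(\g)-O(1)$. Since $\beta(\g,\g^-)<0$, this point is $\g^+$, with finitely many exceptions. Hence $\ell-\lambda$ is bounded and $|\g^+-\g^{-1}o|\geq\eta$. Symmetrically, $|\g^--\g o|\geq\eta$.

Suppose that $\g$ has an $(r/2,K')$-cut $g$, with $K'$ large. Lemma \ref{l:stable} with $(x,y)=(\g^-,\g^+)$ gives $g^{-1}\g g\in\cS_0$. If $\g\in\cS$, the same lemma shows that $u_0g$ is a cut of $u_0\g v_0$. Then $g$ is a prefix of $\g$, so $\g\in\cS_0$. We can therefore take $\cR\subset E(r/2,K')$, up to a finite set.
\end{proof}

\section{Twisted Ruelle operators}\label{s:ruelle}

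Put $Y=\overline{U^+}$, and let $|s|$ be the length of a word $s\in\cS$. By (\ref{e:beta}) and Lemma \ref{l:contr}, the functions $\beta(g,\cdot)-\ell(g)$, for $g\in\cS\cup\cU$, are uniformly bounded and uniformly Lipschitz on $Y$. Moreover $\|ss'\|\asymp\|s\|\|s'\|$ and $\|usv\|\asymp\|u\|\|s\|\|v\|$.

Fix $\eps_0>0$ such that $\cA,\cU,\cV,\cE,\cR$ have exponent smaller than $\delta-\eps_0$. By Lemma \ref{l:free}, $\cS$ has exponent $\delta$. In this section $|\re z-\delta|\leq\eps_0$.

For a unitary representation $\pi$ on a Hilbert space $\mathcal H$, define an operator on the Lipschitz maps $Y\to\mathcal H$ by
$$L_zf(x)=\sum_{a\in\cA}e^{-z\beta(a,x)}\pi(a)^{-1}f(ax).$$
It depends holomorphically on $z$.

When $\pi$ is trivial and $z$ is real, the Ruelle--Perron--Frobenius theorem applies. The operator has a simple leading eigenvalue $\mathsf r(z)>0$, with a positive eigenfunction and a positive eigenmeasure, and the rest of its spectrum lies in a smaller disc. The proof by contraction of a cone of log-Lipschitz functions \cite{Liv} is unchanged for a countable alphabet with summable weights.

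One has $\mathsf r(z)^n\asymp\sum_{|s|=n}\|s\|^{-z}$ and $\|s\|\geq2^{|s|}$. So $\mathsf r(\delta)=1$ and $\mathsf r'(\delta)<0$. Decreasing $\eps_0$, we assume $\mathsf r(\delta-\eps_0)<2$. Uniformly in $\pi$,
\begin{equation}\label{e:trivial}
\|L_z^n\|\leq C(1+|z|)\,\mathsf r(\re z)^n.
\end{equation}

Let $h$ be the eigenfunction at $\delta$, and put
$$w_s(x)=e^{-\delta\beta(s,x)}h(sx)/h(x).$$
Then $\sum_{|s|=n}w_s=1$ and $w_s\asymp\|s\|^{-\delta}$. Fix $A\geq1$ such that all $\log w_s$ and $\beta(s,\cdot)$ are $A$-Lipschitz. Let $\nu$ be the invariant probability measure of the Markov operator $f\mapsto\sum_aw_a\,f\circ a$.

\subsubsection*{Frequency zero}

\begin{prop}\label{p:low}
If $\pi$ has gap $\kappa$, then $\|(1-uL_\delta)^{-1}\|\leq C(\kappa)$ for all $u\in[0,1]$.
\end{prop}

\begin{proof}
Put $R=\frac12(1+h^{-1}L_\delta h)$. For a constant $A_1$ independent of $\pi$,
$$\|R^nf\|_\infty\leq\|f\|_\infty,\qquad\Lip(R^nf)\leq A_1\|f\|_\infty+(3/4)^n\Lip f.$$
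Use the norm $\max(\|f\|_\infty,\Lip f/4A_1)$, and let $f$ have norm at most one. For $n\geq5$ we get $\Lip(R^nf)\leq2A_1$.

The vector $R^nf(x)$ is a convex combination of the vectors $\mathsf v_s=\pi(s)^{-1}f(sx)$, $|s|\leq n$, which lie in the unit ball. The coefficient of each $\mathsf v_s$ is bounded below independently of $x$ and $\pi$. Take $s=a_0^{n-1}$ for a fixed letter $a_0$. Then
$$\mathsf v_{sa}=\pi(a)^{-1}\mathsf v_s+O(2^{-n})\qquad(a\in\cA).$$
A finite subset of $\cA$ generates $\G$, and $\pi$ has a gap $\kappa'\gg\kappa$ with respect to it. Fix $n$ large in terms of $\kappa$. Either $|\mathsf v_s|\leq1/2$, or $|\mathsf v_{sa}-\mathsf v_s|\geq\kappa'/4$ for some $a$ in this subset. By uniform convexity, $|R^nf(x)|\leq1-\eta$, with $0<\eta\leq1/2$ depending only on $\kappa$.

Thus $\|R^n\|\leq1-\eta$. Conclude with $1-uh^{-1}L_\delta h=(1+u)\big(1-\frac{2u}{1+u}R\big)$.
\end{proof}

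\subsubsection*{Nonzero frequencies}

\begin{prop}\label{p:high}
For $0<t_0\leq1$ there are $B,C,c>0$ such that
$$\|L^n_{\delta+it}\|\leq C(1+|t|)^Be^{-cn}$$
for all $n$, all $|t|\geq t_0$ and all unitary representations $\pi$.
\end{prop}

The proof takes up this subsection. We use Dolgopyat's majorants \cite{Dol}, in the vector-valued form of \cite{OW}. As in Tsujii--Zhang \cite{TZ}, the gains are accumulated along a random orbit. We begin with two consequences of irreducibility.

\begin{lemma}\label{l:words}
There are $c_0,r_0>0$ and $C_1\geq1$ such that, for every large $m$, there are words $s_1,\dots,s_d,s'_1,\dots,s'_d$ of length $m$ with the following properties.
\begin{enumerate}
\item[i)] If $x,y\in Y\cap\Lambda$ and $|x-y|\leq r_0$, then two of the numbers $\beta(s_i,y)-\beta(s_i,x)$ differ by at least $c_0|x-y|$.
\item[ii)] If $s\in\cS$ and $y_i\in\Lambda\cap s'_iY$, then the diameter of $\{sy_1,\dots,sy_d\}$ lies between $C_1^{-1}e^{-\alpha(s)}$ and $C_1e^{-\alpha(s)}$.
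\end{enumerate}
\end{lemma}

\begin{proof}
Fix a letter $a$. Then $(a^k)^*$ converges to a line $\theta$, and $a^kY$ shrinks to $a^+$. As $\cS$ generates $\G$, the lines $g^t\theta$ for $g\in\cS$ span $\R^d$, and so do the lines $ga^+$. Choose $h_i,h_i'\in\cS$ such that the $d$ lines $\theta_i=h_i^t\theta$ are independent, and likewise the lines $h'_ia^+$. Put
$$s_i=a^{m-|h_i|}h_i,\qquad s'_i=h'_ia^{m-|h'_i|}.$$

As $m\to\infty$ one has $s_i^*\to\theta_i$. So $\beta(s_i,\cdot)-\ell(s_i)$ converges to $\frac12\log\langle\theta_i,\cdot\rangle$ in Lipschitz norm on $Y$. On the set of lines, the differences of these limits are logarithms of absolute values of affine coordinates. They form a locally bi-Lipschitz chart near the compact set $Y\cap\Lambda$. This proves i).

The upper bound in ii) is Lemma \ref{l:contr}. For large $m$, unit vectors $e_i$ in the lines $y_i$ form a basis with determinant bounded away from zero. The same then holds for the basis $(e_i\wedge e_j)_{i<j}$. So $|se_i\wedge se_j|\gg\sigma_1(s)\sigma_2(s)$ for some $i,j$. Since $|se_i||se_j|\leq\sigma_1(s)^2$, the lower bound follows.
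\end{proof}

Put $M=\max(4A,1/r_0)/t_0$ and $\tau=M|t|$, and equip $Y$ with the metric $D(x,y)=\tau|x-y|$. For this metric, $\log w_s$ and $t\beta(s,\cdot)$ are $\frac14$-Lipschitz.

Fix $m$ large, independently of $t$ and $\pi$, so that Lemma \ref{l:words} applies and
$$\vartheta:=2^{-m}\leq\min\Big(\frac18,\frac{c_0}{128M}\Big).$$
Let $\cB$ be the set of words of length $m$. For large $m$ we also have, for all $s\in\cS$ and $b\in\cB$,
\begin{equation}\label{e:alpha}
\alpha(s)+1\leq\alpha(sb),\qquad\alpha(bs)\leq\alpha(s)+d\,\ell(b).
\end{equation}
The first inequality holds because $\sigma_1\sigma_2$ is submultiplicative, $\sigma_1(sb)\gg\sigma_1(s)\sigma_1(b)$, and $\alpha(b)$ is large. The second holds because $\sigma_1(b)/\sigma_d(b)\leq\|b\|^d$. Put
$$Q=h^{-1}L^m_{\delta+it}h,\qquad PH=\sum_{b\in\cB}w_b\,H\circ b.$$

Say that $H:Y\to(0,\infty)$ \emph{dominates} $f:Y\to\mathcal H$ if $\log H$ is $1$-Lipschitz for $D$, $|f|\leq H$, and $|f(x)-f(y)|\leq4D(x,y)H(x)$ whenever $D(x,y)\leq1$.

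\begin{lemma}\label{l:dom}
Suppose that $H$ dominates $f$. Put
$$G=(PH^2)^{1/2},\qquad\phi=|Qf|/G,\qquad\chi=(5+\phi)/6.$$
Then $\chi\leq1$, and $\chi G$ dominates $Qf$.

Moreover, there are $C_2,\eta_1>0$, independent of $t,\pi,f,H$, with the following property. If $\eta\leq\eta_1$, and $x,y\in Y\cap\Lambda$ satisfy $D(x,y)\leq1$ and $\phi(x),\phi(y)\geq1-\eta$, then $D(x,y)\leq C_2\sqrt\eta$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $|Qf|\leq PH\leq G$. The function $\log G$ is $(\frac18+\vartheta)$-Lipschitz, hence $\frac14$-Lipschitz. For $D=D(x,y)\leq1$, the factor $w_be^{-it\beta(b,\cdot)}$ changes by at most $w_b(x)D$ between $x$ and $y$. Therefore
$$|Qf(x)-Qf(y)|\leq(e^\vartheta+4\vartheta)D\,PH(x)\leq2D\,G(x).$$
It follows that $\phi$ is $3$-Lipschitz, and $\log\chi$ is $\frac35$-Lipschitz. As $\max(\phi,\frac56)\leq\chi\leq1$, the first assertion is proved.

Put $\mathsf v_b(x)=e^{-it\beta(b,x)}\pi(b)^{-1}f(bx)$. If $\phi(x)\geq1-\eta$, then
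$$\sum_bw_b(x)\Big(|\mathsf v_b(x)-Qf(x)|^2+H(bx)^2-|\mathsf v_b(x)|^2\Big)=G(x)^2-|Qf(x)|^2\leq2\eta G(x)^2.$$
Let $p>0$ be a lower bound for the weights $w_{s_i}$. Put $\eps=\sqrt{2\eta/p}$, and choose $\eta_1$ so that $\eps\leq1/2$. All the terms above are nonnegative, so
$$|\mathsf v_{s_i}(x)-Qf(x)|\leq\eps G(x),\qquad H(s_ix)\leq2G(x).$$
The same holds at $y$, and $G(y)\leq2G(x)$.

Let $\omega_j=t(\beta(s_j,y)-\beta(s_j,x))$. We have
$$|\mathsf v_{s_j}(y)-e^{-i\omega_j}\mathsf v_{s_j}(x)|=|f(s_jy)-f(s_jx)|\leq8\vartheta D\,G(x).$$
Hence $|Qf(y)-e^{-i\omega_j}Qf(x)|\leq(3\eps+8\vartheta D)G(x)$ for every $j$. Since $|Qf(x)|\geq G(x)/2$, we get
$$|e^{-i\omega_j}-e^{-i\omega_k}|\leq12\eps+32\vartheta D\qquad\text{for all }j,k.$$
By Lemma \ref{l:words} i), some pair satisfies $c_0D/M\leq|\omega_j-\omega_k|\leq1/2$. For this pair, the left side is at least $c_0D/2M$. The choice of $\vartheta$ gives $D\leq48M\eps/c_0$.
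\end{proof}

\begin{proof}[Proof of Proposition \ref{p:high}]
Let $\|f\|_\infty\leq1$ and $\Lip f\leq1$. Then $H_0=1$ dominates $f$. Iterating Lemma \ref{l:dom} gives functions $\phi_j$, $\chi_j$ and $H_j=\chi_j(PH_{j-1}^2)^{1/2}\leq1$, where $H_j$ dominates $Q^jf$.

\emph{A random orbit.} Let $b_1,b_2,\dots$ be the random elements of $\cB$ with $\mathbb P(b_1\cdots b_k=s)=\int w_s\,d\nu$. Uniformly in the past,
\begin{equation}\label{e:gibbs}
\mathbb P(b_{k+1}=b\mid b_1,\dots,b_k)\asymp\|b\|^{-\delta}.
\end{equation}
Let $x_j\in Y\cap\Lambda$ be the limit of $b_{j+1}\cdots b_kY$ as $k\to\infty$. The pair $(b_1\cdots b_n,x_n)$ has law $w_s(x)\,d\nu(x)$. Unwinding the recursion for $H_n$ gives
\begin{equation}\label{e:prod}
\int H_n^2\,d\nu=\mathbb E\prod_{j=1}^n\chi_j(x_j)^2.
\end{equation}

Put $\Theta=\log(C_1\tau)$, and let $n\geq2\Theta+4$. For $n/2<k\leq n$, let $j(k)$ be the largest $j$ with $\alpha(b_{j+1}\cdots b_k)\geq\Theta$. By (\ref{e:alpha}), $1\leq j(k)<k$, and for $j=j(k)$,
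$$\Theta\leq\alpha(b_{j+1}\cdots b_k)\leq\Theta+d\,\ell(b_{j+1}).$$
In particular, at most $1+d\,\ell(b_{j+1})$ values of $k$ have $j(k)=j$. Call $k$ \emph{good} if $\ell(b_{j(k)+1})\leq K$, for a constant $K$ that we now choose. This event depends only on $b_1,\dots,b_k$.

\emph{Many times are good.} The number of $k$ that are not good is at most $\sum_{j\leq n}J(b_j)$, where $J=(1+d\ell)\mathbf 1_{\ell>K}$. By Proposition \ref{p:gap}, $\sum_{b\in\cB}\|b\|^{-\delta+d\eps_1}<\infty$ for some $\eps_1>0$. By (\ref{e:gibbs}), we can fix $K$ so that
$$\mathbb E(e^{\eps_1J(b_{j+1})}\mid b_1,\dots,b_j)\leq e^{\eps_1/8}.$$
By Markov's inequality, the number $N$ of good times is at least $n/4$, outside an event of probability at most $e^{-\eps_1n/8}$.

\emph{A good time gives a chance of cancellation.} Fix $\eta\leq\eta_1$ with $C_2\sqrt\eta<C_1^{-2}e^{-dK}$, and put
$$Z_j=\{x\in Y\cap\Lambda:\phi_j(x)\geq1-\eta\}.$$
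Let $k$ be good, $j=j(k)$ and $s=b_{j+1}\cdots b_k$. If all the sets $ss'_iY$ met $Z_j$, Lemma \ref{l:words} ii) would give two points of $Z_j$ at $D$-distance between $C_1^{-2}e^{-dK}$ and $1$. Lemma \ref{l:dom} forbids this.

Take the first $i$ such that $ss_i'Y$ misses $Z_j$, and call $k$ a \emph{success} if $b_{k+1}=s'_i$. In that case $x_j\notin Z_j$, so $\chi_j(x_j)\leq1-\eta/6$. By (\ref{e:gibbs}), a good time is a success with conditional probability at least a constant $p_1>0$.

The number $S$ of successes therefore satisfies $\mathbb E\big(2^{-S}(1-p_1/2)^{-N}\big)\leq1$. So for some $c_1>0$, we have $S\geq c_1n$ outside an event of exponentially small probability. The successes involve at least $S/(1+dK)$ different indices $j$. By (\ref{e:prod}),
$$\int H_n^2\,d\nu\leq3e^{-c_2n}\qquad(n\geq2\Theta+4),$$
with $c_2>0$ independent of $t$, $\pi$ and $f$.

\emph{Conclusion.} We have $H_{2n}^2\leq P^nH_n^2$ and $\Lip(H_n^2)\leq2\tau$. The spectral gap of $P$ then gives
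$$\|H_{2n}\|_\infty^2\leq3e^{-c_2n}+C\tau e^{-c_3n}.$$
The sequence $\|H_n\|_\infty\leq1$ is nonincreasing and $\Theta=O(\log\tau)$. So $\|H_n\|_\infty\leq C\tau^Be^{-cn}$ for all $n$, with suitable $B$ and $c$. By domination, the Lipschitz norm of $Q^nf$ is $O(\tau\|H_n\|_\infty)$. Powers of $L_{\delta+it}$ not divisible by $m$ are handled by (\ref{e:trivial}).
\end{proof}

\subsubsection*{The resolvent}

\begin{thm}\label{t:res}
For $\kappa>0$ there are $\eps,B,C>0$ such that, if $\pi$ has gap $\kappa$, then
$$\|(1-uL_z)^{-1}\|\leq C(1+|z|)^B\qquad(|\re z-\delta|\leq\eps,\ 0\leq u\leq1).$$
For the trivial representation, $(1-L_z)^{-1}$ has a simple pole at $\delta$ and no other in such a strip. It satisfies the same kind of bound away from $\delta$.
\end{thm}

\begin{proof}
By (\ref{e:trivial}) and Cauchy's estimate, $\|L_z-L_\delta\|=O(|z-\delta|)$ near $\delta$, uniformly in $\pi$. So Proposition \ref{p:low} gives the bound for $|z-\delta|\leq3t_0$, where $t_0<\eps_0$ depends only on $\kappa$. For the trivial representation, use instead analytic perturbation of the simple eigenvalue $\mathsf r(z)$, together with $\mathsf r'(\delta)\neq0$.

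Let $|t|\geq2t_0$. The function $\log\|L_z^n\|$ is subharmonic on the left and right half-discs of radius $t_0$ about $\delta+it$. Proposition \ref{p:high} bounds it on their common diameter, and (\ref{e:trivial}) bounds it on the arcs. The harmonic measure of an arc tends to zero at the center. So for some $\eps\leq t_0$ independent of $t$ and $\pi$,
$$\|L^n_{\sigma+it}\|\leq C(1+|t|)^Be^{-cn/2}\qquad(|\sigma-\delta|\leq\eps).$$
Now sum the Neumann series.
\end{proof}

\section{The uniform spectral gap problem}\label{s:main}

\subsubsection*{Ball averages}

The passage from Ruelle operators to orbit sums goes back to Lalley \cite{Lal}.

\begin{proof}[Proof of Theorem B]
Let $\pi$ have gap $\kappa$, or be trivial. Put $\mathcal Q_\pi(z)=\sum_\g\|\g\|^{-z}\pi(\g)^{-1}$. For a unit vector $\mathsf v$, the function
$$F_z=\sum_{u\in\cU}e^{-z\beta(u,\cdot)}\pi(u)^{-1}\mathsf v$$
has Lipschitz norm $O(1+|z|)$ on $Y$, for $|\re z-\delta|\leq\eps_0$. Lemma \ref{l:free} and (\ref{e:beta}) give, for $\re z>\delta$,
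$$\mathcal Q_\pi(z)\mathsf v=\sum_{\g\in\cE}\|\g\|^{-z}\pi(\g)^{-1}\mathsf v+\sum_{v\in\cV}\|v\|^{-z}\pi(v)^{-1}\big[(1-L_z)^{-1}F_z\big](vo).$$
By Theorem \ref{t:res}, $\mathcal Q_\pi$ extends to $\re z\geq\delta-\eps$ with norm $O((1+|z|)^B)$, for a new integer $B$. The only exception is a simple pole at $\delta$ when $\pi$ is trivial. Its residue is positive, because $F_\delta$, $h$ and the eigenmeasure are positive.

Let $\psi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0<\omega\leq1$ put $\Psi(z)=\int\psi(y/\omega)e^{zy}dy$. Then $\Psi(\delta)=1/\delta+O(\omega)$, and $\Psi(z)=O(\omega^{-B-1}|z|^{-B-2})$ in the strip. Mellin inversion gives
$$\sum_\g\psi\Big(\frac{\ell(\g)-\log T}\omega\Big)\pi(\g)^{-1}=\frac1{2\pi i}\int_{\re z=\delta+\eps}\mathcal Q_\pi(z)\Psi(z)T^z\,dz.$$
Move the line to $\re z=\delta-\eps$, and take $\omega=T^{-\eps/(B+2)}$. The result is $O(\omega T^\delta)$ if $\pi$ has gap $\kappa$, and $cT^\delta+O(\omega T^\delta)$ if $\pi$ is trivial.

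For trivial $\pi$, the sharp count lies between the smoothed sums at $Te^{-\omega}$ and at $T$. This proves the second assertion. It also shows that $O(\omega T^\delta)$ elements have $T<\|\g\|\leq Te^\omega$, which removes the smoothing for every $\pi$. Taking adjoints finishes the proof.
\end{proof}

\subsubsection*{Zeta functions}

Assume here that $\G$ is torsion-free. For $\pi$ of finite dimension, put
$$\log\zeta_\pi(z)=\sum_{[\g]}\sum_{k\geq1}\frac1k\tr\pi(\g^{-k})\,e^{-kz\lambda(\g)},$$
where $[\g]$ runs over the primitive loxodromic classes.

\begin{prop}\label{p:zeta}
If $\pi$ has gap $\kappa$, then $\log\zeta_\pi$ extends holomorphically to $\re z>\delta-\eps$, where $\eps>0$ depends only on $\kappa$.
\end{prop}

\begin{proof}
Put $Z_n(z)=\sum_{|s|=n}e^{-z\beta(s,s^+)}\tr\pi(s)^{-1}$. By Lemma \ref{l:periodic}, the difference $\log\zeta_\pi-\sum_{n\geq1}Z_n/n$ is a series that converges absolutely for $\re z>\delta-\eps_0$.

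We use Ruelle's telescoping argument \cite{Rue}. Fix $y\in Y$. For a unit vector $\mathsf v$ put $f_s=e^{-z\beta(s,\cdot)}\pi(s)^{-1}\mathsf v$, so that $L_z^kf_w=\sum_{|s|=k}f_{ws}$. Let $\bar w$ be the word $w$ without its last letter. Then
$$f_s(s^+)=f_s(y)+\sum_w\big(f_s(wy)-f_s(\bar wy)\big)+f_s(s^+)-f_s(sy),$$
where $w$ runs over the nonempty prefixes of $s$. Put $R=(1-uL_z)^{-1}$ for $0\leq u\leq1$. For $\re z>\delta$, summing over $s$ gives
\begin{multline*}
\sum_{s\neq1}u^{|s|}f_s(s^+)=uL_zRf_1(y)\\+\sum_{w\neq1}u^{|w|}\big(Rf_w(wy)-Rf_w(\bar wy)+f_w(w^+)-f_w(wy)\big).
\end{multline*}

The three points $wy,\bar wy,w^+$ are within $O(2^{-|w|})$ of each other. So the term indexed by $w$ is $O(u\,2^{-|w|}\|w\|^{-\re z})$, locally uniformly in the strip of Theorem \ref{t:res}. This is summable, because $\mathsf r(\re z)<2$. Take the scalar product with $\mathsf v$, sum over an orthonormal basis, and integrate against $du/u$ on $[0,1]$. This continues $\sum Z_n/n$ to the strip.
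\end{proof}

\subsubsection*{The main theorem}

\begin{thm}[Salehi Golsefidy--Varj\'u \cite{SGV}, Salehi Golsefidy \cite{SG}, Bourgain--Varj\'u \cite{BV}]\label{t:exp}
Let $\G\subset\SL(N,\Z)$ be finitely generated, with connected semisimple Zariski closure $\mathbf G$, and fix $n\geq1$. Let $\pi_q$ be the representation of $\G$ on the functions of sum zero on $\G/\G(q)$. Then the $\pi_q$ have a common gap, as $q$ runs over the prime powers and over the divisors of $n$-th powers of square-free integers. If $\mathbf G=\SL_N$, they have a common gap for all $q\geq1$.
\end{thm}

\begin{proof}[Proof of Theorem A]
We prove it for all the moduli of Theorem \ref{t:exp}. The cardinality in i) is a matrix entry of $\sum_{\|\g\|\leq T}\g$ acting on $\ell^2(\G/\G(q))$. This space is the sum of the constants and of $\pi_q$. By Theorem B, the constants contribute $cT^\delta/[\G:\G(q)]+O(T^{\delta-\eps})$, and $\pi_q$ contributes $O(T^{\delta-\eps})$, uniformly in $q$. Partial summation continues the Poincar\'e series.

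For ii), the induction formula for $L$-functions \cite{PP} gives $\zeta_{\G(q)}=\zeta_\G\,\zeta_{\pi_q}$. Apply Proposition \ref{p:zeta}.
\end{proof}

\subsubsection*{The affine sieve}

\begin{proof}[Proof of the Corollary]
We follow \cite{BGS1,NS}. By strong approximation \cite{Nori}, there is $q_0$ such that the closure of $\G$ in $\prod_p\mathbf G(\Z_p)$ contains $\prod_{p\nmid q_0}\mathbf G(\Z_p)$. By the Lang--Weil estimate, $f$ vanishes on a proportion $\mu(p)=k/p+O(p^{-3/2})$ of $\mathbf G(\mathbb F_p)$. Enlarge $q_0$ so that, for $p\nmid q_0$, $\mathbf G$ has good reduction and $\mu(p)<1$. Choose $\g_0\in\G$ with $f(\g_0)\neq0$, and put $q_1=q_0f(\g_0)^2$.

Fix a coset of $\G(q_1)$, and let $q$ be square-free and prime to $q_1$. Theorem A, as proved above, applies uniformly to the moduli $q_1q$. So the number of $\g$ in the coset with $\|\rho(\g)\|\leq T$ and $q\mid f(\g)$ is
$$\frac{cT^\delta}{[\G:\G(q_1)]}\prod_{p\mid q}\mu(p)+O(q^{N^2}T^{\delta-\eps}).$$
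This is a sieve problem of dimension $k$, whose level of distribution is a power of $T$. Let $a>0$ be small. By the fundamental lemma \cite{FI}, the number of these $\g$ for which $f(\g)$ has no prime factor $p\leq T^a$ with $p\nmid q_1$ is $\asymp T^\delta/(\log T)^k$.

On the coset of $\g_0$, the valuation of $f$ at each $p\mid q_1$ is constant. Also $|f(\g)|\leq T^{O(1)}$, by the Cartan decomposition and the assumption on $\rho$. So for the surviving $\g$, the integer $f(\g)$ has boundedly many prime factors. This is the lower bound.

If all $|f_i(\g)|$ are prime, then either $\g$ survives or some $|f_i(\g)|\leq T^a$. Take a prime $p\asymp T^{a'}$, with $a'=\eps/(N^2+1)$. The polynomial $f_i$ takes a given value on a proportion $O(1/p)$ of $\mathbf G(\mathbb F_p)$. By Theorem A, it takes a given integer value on $O(T^{\delta-a'})$ elements of the ball. For $a<a'$ the second case is therefore negligible. Summing over the cosets of $\G(q_1)$ gives the upper bound.
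\end{proof}

\end{document}
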